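\documentclass[11pt, a4paper]{amsart}
\usepackage[a4paper, margin=2.3cm]{geometry}
\usepackage{amssymb}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\torus}{\mathbb{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hD}{\widehat{D}}
\newcommand{\hO}{\widehat{\Omega}}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{defi}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
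\numberwithin{equation}{section}

\title[Equivalence of unbounded Reinhardt and circular domains]{Torus actions and holomorphic equivalence of unbounded Reinhardt and circular domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the holomorphic equivalence problem for Reinhardt domains in $\cc^n$, with no assumption of boundedness or hyperbolicity. Suppose that $D_1$ and $D_2$ are biholomorphic Reinhardt domains. We show that a monomial map carries $D_1$ onto $D_2$ whenever $D_1$ is pseudoconvex, or is the interior of its closure, or meets every coordinate hyperplane. For arbitrary Reinhardt domains the same holds up to a nowhere dense set. As a consequence, any two $n$-dimensional compact tori of automorphisms of an $n$-dimensional Stein manifold are conjugate. We also prove that biholomorphic circular domains containing the origin, bounded or not, are linearly equivalent. The method is adapted from the classification of tensor algebras of stochastic matrices by Dor-On and Markiewicz.
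\end{abstract}
\maketitle

\section{Introduction}

This paper concerns domains in $\cc^n$ that are invariant under a torus of rotations, and asks how much of the torus action is remembered by the complex structure. For bounded domains the answer has been known for decades. We concentrate on unbounded domains, whose automorphism groups are often infinite dimensional, and we approach them with a technique that comes from the isomorphism problem for non-self-adjoint operator algebras.

A \emph{Reinhardt domain} is a connected open subset of $\cc^n$ that is invariant under coordinatewise multiplication by $\torus^n$. A \emph{monomial map} has the form
\begin{equation}\label{eq:monomial}
\phi(z)_i = c_i\, z_1^{A_{i1}}\cdots z_n^{A_{in}}, \qquad A\in GL_n(\zz),\quad c_i\in\cc^*,
\end{equation}
and two Reinhardt domains are \emph{algebraically equivalent} if some monomial map extends to a biholomorphism between them. The holomorphic equivalence problem asks whether biholomorphic Reinhardt domains must be algebraically equivalent. It goes back to Thullen~\cite{Th}. The answer is positive for bounded domains containing the origin by Sunada~\cite{Su}, for all bounded domains by Shimizu~\cite{Sh1}, and for Kobayashi hyperbolic domains by Kruzhilin~\cite{Kr}. In these cases the automorphism group is a Lie group, and one can appeal to the conjugacy of its maximal tori.

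Without hyperbolicity this tool is lost. The domain $\{|z_1z_2|<1\}$ already has the automorphisms $(z_1e^{f(z_1z_2)},z_2e^{-f(z_1z_2)})$, where $f$ is any holomorphic function on the disc. Shimizu~\cite{Sh2} introduced the Liouville foliation in order to treat families of such domains in $\cc^2$, and the two-dimensional problem was solved by Soldatkin~\cite{So}. See \cite{Sh3} for a further class of unbounded domains and for the relation with conjugacy of torus actions, and \cite{JP1} for a general account. To our knowledge, for $n\ge3$ only special families of non-hyperbolic domains have been treated, and the problem has been open even for pseudoconvex domains.

The situation is similar for \emph{circular} domains, which are only required to be invariant under scalar rotations. Cartan~\cite{Ca} proved that an origin-preserving biholomorphism between bounded circular domains is linear. Kaup and Upmeier~\cite{KU} and Braun, Kaup and Upmeier~\cite{BKU} showed that biholomorphic bounded circular domains containing the origin are linearly equivalent. Cartan's theorem is false for unbounded domains, as the example above shows.

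In the theory of operator algebras, on the other hand, one routinely replaces an isomorphism by a graded one while knowing very little about the automorphism group. Dor-On and Markiewicz~\cite[Sections 6 and 7]{DM}, building on the disc trick of Davidson, Ramsey and Shalit~\cite[Proposition 4.7]{DRS}, do this in two steps for tensor algebras of stochastic matrices. They first replace an isomorphism $\varphi$ by a word $\varphi\circ\alpha_\Lambda\circ\varphi^{-1}\circ\alpha_\Theta\circ\varphi$, where $\alpha_\Lambda$ and $\alpha_\Theta$ belong to tori of gauge automorphisms of the two algebras. For suitable $\Lambda$ and $\Theta$ the word is semi-graded. They then discard its higher order terms and obtain a graded isomorphism. See \cite{HS} for a later development of the disc trick.

We follow the same two steps. In \cite{DM} the word is chosen by looking at M\"obius transformations of discs. No such discs need exist here, so we allow words of any length and choose them in a finite dimensional quotient of the Lie algebra generated by the two tori. Most of the work goes into finding this quotient. We also borrow the decomposition of vector fields into weight components from \cite{KU, BKU, Su}, and the use of the Liouville foliation from \cite{Sh2}.

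Our results are as follows. Let $D_1$ and $D_2$ be biholomorphic Reinhardt domains in $\cc^n$. Then they are algebraically equivalent provided that $D_1$ is pseudoconvex, or is the interior of its closure, or meets every coordinate hyperplane, or has a logarithmic image whose closure is not a union of parallel lines. With no hypothesis at all, they become algebraically equivalent once each is enlarged by a canonical nowhere dense set (Theorem~\ref{theorem:main}). It follows that a connected Stein manifold of dimension $n$ has at most one conjugacy class of $n$-dimensional compact tori of automorphisms (Corollary~\ref{corollary:stein}). Moreover, any two biholomorphic circular domains containing the origin are linearly equivalent (Corollary~\ref{corollary:circular}). We do not decide whether the nowhere dense sets can be matched when all four of the above conditions fail.

The paper is arranged as follows. Section~\ref{section:prelim} collects the standard results that we use. In section~\ref{section:words} we show how to choose a word, given a finite dimensional quotient. Section~\ref{section:circular} treats circular domains. In section~\ref{section:fields} we construct the quotient for Reinhardt domains, and in section~\ref{section:reinhardt} we pass to a monomial map and prove the main results.

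\section{Preliminaries}\label{section:prelim}

\subsection*{Reinhardt and circular domains}
We write $\Pi_j=\{z_j=0\}$ and $\Log z=(\log|z_1|,\dots,\log|z_n|)$, and we denote by $e_1,\dots,e_n$ the standard basis of $\rr^n$.

\begin{defi}
Let $D$ be a Reinhardt domain. We set $D^*=D\cap(\cc^*)^n$ and call $\Log D^*$ the \emph{logarithmic image} of $D$. We also set
$$
J=J(D)=\{\, j \mid D\cap\Pi_j\neq\emptyset \,\}, \qquad X_J=\{\, z\in\cc^n \mid z_j\ne0 \text{ for all } j\notin J\,\}.
$$
The \emph{solid hull} of $D$ is $D^s=X_J\cap\inter\overline{D}$, and $D$ is \emph{solid} if $D=D^s$.
\end{defi}

The set $D^s$ is a solid Reinhardt domain with $J(D^s)=J(D)$, and $D^s\setminus D$ is nowhere dense. A Reinhardt domain that equals the interior of its closure is solid. If $D$ is solid with logarithmic image $\Omega$, then $\Omega$ is \emph{regular open}, meaning that $\Omega=\inter\overline\Omega$, and
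\begin{equation}\label{eq:solid}
D=X_J\cap\inter\overline{\Log^{-1}\Omega}.
\end{equation}

The next theorem is classical; see \cite[Chapter 1]{JP1} and \cite[Chapters 2 and 3]{JP2}.

\begin{theorem}[Envelopes of holomorphy]\label{theorem:envelope}
Let $D$ be a Reinhardt domain, or a circular domain containing the origin. Then the envelope of holomorphy of $D$ is a pseudoconvex domain $\hD\subseteq\cc^n$, and every biholomorphism between two such domains extends to a biholomorphism between their envelopes. Moreover:
\begin{enumerate}
\item If $D$ is circular and contains the origin, then $\hD$ is balanced. A balanced pseudoconvex domain has the form $\{h<1\}$, where $h$ is plurisubharmonic and $h(\lambda z)=|\lambda|h(z)$.
\item If $D$ is Reinhardt, then so is $\hD$, and $J(\hD)=J(D)$.
\item A pseudoconvex Reinhardt domain is solid and has convex logarithmic image. It is stable under multiplying any coordinate $z_j$ with $j\in J$ by a number of modulus at most $1$.
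\end{enumerate}
\end{theorem}

We will use the same letter for a biholomorphism and its extension. Since $\hD$ is solid, we have $D^s=\hD\cap\inter\overline D$. Hence a biholomorphism $D_1\to D_2$ maps $D_1^s$ onto $D_2^s$.

\begin{remark}\label{remark:topology}
Let $D$ be a pseudoconvex Reinhardt domain. By item (3), both $D$ and the hypersurfaces $D\cap\Pi_j$, $j\in J$, deformation retract onto $D\cap\bigcap_{j\in J}\Pi_j$. This set is the projection of $D$ to the remaining coordinates, so it is the product of a torus and a convex set. Therefore each $D\cap\Pi_j$ is connected, and the winding numbers of the coordinates $z_j$, $j\notin J$, identify $H_1(D,\zz)$ with $\bigoplus_{j\notin J}\zz e_j$.
\end{remark}

\subsection*{Lie groups and vector fields}
A holomorphic vector field $Y$ is identified with the equation $\dot z=Y(z)$ in real time, and it is \emph{complete} if its flow exists for all real times. Spaces of vector fields carry the topology of locally uniform convergence. For a biholomorphism $F$ we write $F^*Y=(F^{-1})_*Y$.

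The following is a consequence of the conjugacy of maximal compact subgroups and of maximal tori in a compact group; see \cite{HN}.

\begin{theorem}\label{theorem:tori}
Let $K_1$ and $K_2$ be compact tori in a connected Lie group $S$. Then there is $s\in S$ such that $K_1$ and $sK_2s^{-1}$ lie in a common compact torus.
\end{theorem}

\begin{theorem}[Sussmann \cite{Sus}, Nagano \cite{Na}]\label{theorem:orbits}
\leavevmode
\begin{enumerate}
\item Let $G$ be the group generated by the flows of a family $\mathcal X$ of complete smooth vector fields on a manifold. Every orbit of $G$ is an immersed submanifold, whose tangent space at $p$ is spanned by the vectors $(g_*X)(p)$ with $g\in G$ and $X\in\mathcal X$.
\item Let $\fr$ be a Lie algebra of real analytic vector fields and let $\fr(x)=\{\xi(x)\mid\xi\in\fr\}$. Then $\dim\fr(x)$ is constant along the integral curves of each element of $\fr$.
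\end{enumerate}
\end{theorem}

\section{Words in two tori}\label{section:words}

In this section $\torus$ is either the circle of scalar rotations or the full torus $\torus^n$, and $\ft$ is the real space of vector fields that generate its action. We fix $\torus$-invariant domains $M_1,M_2\subseteq\cc^n$ and a biholomorphism $F:M_1\to M_2$.

\begin{defi}
Let $G$ be the group of automorphisms of $M_1$ generated by $\torus$ and $F^{-1}\torus F$. A \emph{word in $F$} is a biholomorphism $F\circ g$ with $g\in G$. We denote by $\fg$ the closed real linear span of the fields $g_*X$, where $g\in G$ and $X\in\ft\cup F^*\ft$.
\end{defi}

Thus a word is an alternating composition $F\lambda_1F^{-1}\lambda_2F\lambda_3\cdots$ with $\lambda_i\in\torus$. Suppose that $D_i\subseteq M_i$ are $\torus$-invariant subsets with $F(D_1)=D_2$. Then $D_1$ is $G$-invariant, so every word maps $D_1$ onto $D_2$. If $F'$ is a word in $F$, then $F'^*\ft\subseteq\fg$, and $F'\circ g$ is a word for every $g\in G$. When we replace $F$ by a word, we keep $G$ and $\fg$ unchanged.

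\begin{lemma}\label{lemma:orbits}
\leavevmode
\begin{enumerate}
\item $\fg$ is a real Lie algebra, and each closed $G$-invariant subspace of $\fg$ is an ideal.
\item Let $Z_t(z)$ be a smooth time-dependent vector field with $Z_t\in\fg$ for all $t$. Then every integral curve of $Z_t$ lies in a single orbit of $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\fh\subseteq\fg$ be closed and $G$-invariant, and let $Y\in\fh$. If $X$ is one of the fields spanning $\fg$, its flow lies in $G$. So $[X,Y]$ is the derivative of a curve in $\fh$, and belongs to $\fh$. By linearity and continuity, $[\fg,\fh]\subseteq\fh$. This applies in particular to $\fh=\fg$.

(2) By Theorem~\ref{theorem:orbits}, $Z_t$ is tangent to every orbit. By uniqueness of solutions, the set of times that an integral curve spends in a given orbit is open. These sets partition an interval, so only one of them is nonempty.
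\end{proof}

The next proposition takes the place of the choice of $\Lambda$ and $\Theta$ in \cite{DM}.

\begin{proposition}\label{proposition:word}
Let $\fh\subseteq\fg$ be a closed $G$-invariant subspace of finite codimension. Then there is a word $F'$ in $F$ such that $[\ft,F'^*\ft]\subseteq\fh$.
\end{proposition}

\begin{proof}
The quotient $\fs=\fg/\fh$ is a finite dimensional Lie algebra, on which $G$ acts through a representation $\rho$. We write $\bar X$ for the class of $X\in\fg$. The restrictions of $\rho$ to $\torus$ and $F^{-1}\torus F$ are continuous, with infinitesimal generators $\ad\bar X$ for $X\in\ft$ and $X\in F^*\ft$ respectively. So $S=\rho(G)$ is generated by one-parameter subgroups of $GL(\fs)$. It is therefore a connected Lie subgroup, not necessarily closed, whose Lie algebra contains these generators. In particular the images of the two tori are compact tori of $S$.

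By Theorem~\ref{theorem:tori} there is $g\in G$ such that $\rho(\torus)$ commutes with $\rho(g^{-1}F^{-1}\torus Fg)$. Set $F'=F\circ g$, and let $X\in\ft$ and $Y\in F'^*\ft$. Then $\ad[\bar X,\bar Y]=0$, and hence $(\ad\bar X)^2\bar Y=0$. The operator $\ad\bar X$ is semisimple, since it is a generator of a representation of a compact torus. It follows that $[\bar X,\bar Y]=0$.
\end{proof}

\section{Circular domains and their graded structure}\label{section:circular}

Here $M_1$ and $M_2$ are balanced pseudoconvex domains and $\torus$ is the circle. Thus $\ft=\rr\cdot iE$, where $E(z)=z$ is the Euler field. A holomorphic vector field on $M_1$ has a locally uniformly convergent expansion $Y=\sum_{j\ge0}Y_j$, with $Y_j$ a homogeneous polynomial of degree $j$. We set $Y_j=0$ for $j<0$.

\begin{lemma}\label{lemma:graded}
If $Y\in\fg$, then
\begin{equation}\label{eq:components}
c\,Y_{1+q}+\bar c\,Y_{1-q}\in\fg \qquad\text{for all } q\ge1 \text{ and } c\in\cc.
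\end{equation}
The space $\fh=\fg\cap i\fg$ is closed, $G$-invariant and of finite codimension in $\fg$, and it contains the homogeneous components of its elements.
\end{lemma}

\begin{proof}
For $\lambda\in\torus$ we have $\lambda^*Y=\sum_j\lambda^{j-1}Y_j\in\fg$. Integrating against the real function $c\bar\lambda^q+\bar c\lambda^q$ gives \eqref{eq:components}. It follows that $Y_j\in\fh$ for $j\ge3$, so $Y$ is congruent modulo $\fh$ to a polynomial of degree at most $2$. Clearly $\fh$ is closed and $G$-invariant. As it is a complex space, for $Y\in\fh$ we may integrate $\lambda^*Y$ against $\bar\lambda^{j-1}$, and we get $Y_j\in\fh$.
\end{proof}

\begin{proposition}\label{proposition:origin}
Some word in $F$ preserves the origin.
\end{proposition}

\begin{proof}
By Proposition~\ref{proposition:word} we may assume that the field $Y=F^*(iE)$ satisfies
$$
[iE,Y]=i\sum_j(j-1)Y_j\in\fh .
$$
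Let $V\subseteq\cc^n$ be the complex subspace of constant fields in $\fh$. By Lemma~\ref{lemma:graded}, the value at the origin of any element of $\fh$ lies in $V$. In particular $Y(0)\in V$. Since $\fh$ is an ideal, the bracket $[v_1,[\dots,[v_j,Y]\dots]]$ belongs to $\fh$ for $v_1,\dots,v_j\in V$. Its value at the origin is the derivative $d^jY(0)(v_1,\dots,v_j)$, which therefore lies in $V$. Hence $Y$ is tangent to $V\cap M_1$, and this set is invariant under $F^{-1}\torus F$.

The map $\lambda\mapsto F^{-1}(\lambda F(0))$ is holomorphic near the closed unit disc, and we have just seen that it sends the unit circle into $V$. So its value $a=F^{-1}(0)$ at $\lambda=0$ lies in $V$. The segment from $0$ to $a$ is contained in $M_1$ and is an integral curve of the constant field $a\in\fg$. By Lemma~\ref{lemma:orbits} there is $g\in G$ with $g(0)=a$, and $F\circ g$ is the required word.
\end{proof}

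An origin-preserving map need not be linear, but its higher order terms can be discarded.

\begin{proposition}\label{proposition:linear}
Suppose that $F'$ is a word in $F$ with $F'(0)=0$, and let $A$ be its derivative at the origin. Then $A(M_1)=M_2$, and $A^{-1}F'(p)$ lies in the $G$-orbit of $p$ for every $p\in M_1$.
\end{proposition}

\begin{proof}
We write $F$ for $F'$. The map $F_t(z)=t^{-1}F(tz)$, with $F_0=A$, is holomorphic in $(t,z)$ near $\{|t|\le1\}\times M_1$. Write $M_2=\{h<1\}$ as in Theorem~\ref{theorem:envelope}. For $z\in M_1$ the function $h(F_t(z))$ is subharmonic in $t$, and it is smaller than $1$ when $|t|=1$. So $F_t(M_1)\subseteq M_2$ for $|t|\le1$. The same argument applies to $F^{-1}$, and $(F^{-1})_t$ is inverse to $F_t$. Thus each $F_t$ is a biholomorphism from $M_1$ onto $M_2$.

Since $F(0)=0$, we have $F^*E=E+\sum_{j\ge2}W_j$ with $W_j$ homogeneous of degree $j$. The field $iF^*E$ belongs to $\fg$ and has no constant term. So \eqref{eq:components} gives $W_j\in\fg$ for all $j\ge2$.

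Fix $p\in M_1$ and let $\gamma(t)=F_t^{-1}(F(p))$ for $0\le t\le1$. Differentiating $F_t(\gamma(t))=F(p)$, we see that $\gamma$ is an integral curve of
$$
Z_t(z)=-dF_t(z)^{-1}\,\frac{\partial F_t}{\partial t}(z)=t^{-2}(F^*E)(tz)-t^{-1}z=\sum_{j\ge2}t^{j-2}W_j(z).
$$
This field lies in $\fg$. By Lemma~\ref{lemma:orbits}, the points $\gamma(1)=p$ and $\gamma(0)=A^{-1}F(p)$ belong to the same orbit.
\end{proof}

\begin{theorem}\label{theorem:pairs}
Let $F:M_1\to M_2$ be a biholomorphism between balanced pseudoconvex domains, and let $D_i\subseteq M_i$ be subsets invariant under scalar rotations, with $F(D_1)=D_2$. Then there is $A\in GL_n(\cc)$ with $A(M_1)=M_2$ and $A(D_1)=D_2$.
\end{theorem}

\begin{proof}
Take $F'$ and $A$ from the last two propositions. Since $D_1$ is $G$-invariant, the automorphism $A^{-1}F'$ of $M_1$ maps $D_1$ onto itself. Hence $A(D_1)=F'(D_1)=D_2$.
\end{proof}

Applying this to envelopes of holomorphy, we obtain the following.

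\begin{corollary}[Equivalence of circular domains]\label{corollary:circular}
Two circular domains in $\cc^n$ that contain the origin are biholomorphic if and only if they are linearly equivalent.
\end{corollary}

\section{Vector fields arising from Reinhardt domains}\label{section:fields}

For a Reinhardt domain that omits a coordinate hyperplane, the weights of vector fields are unbounded in both directions, and there is no analogue of Lemma~\ref{lemma:graded}. We obtain a finite dimensional quotient from the geometry of the logarithmic image.

Throughout this section $D$ is a solid Reinhardt domain, and $\Omega\subseteq\hO$ are the logarithmic images of $D$ and $\hD$.

\begin{notation}
Let $L=\{a\in\rr^n\mid\Omega+\rr a=\Omega\}$. We write $L_\cc$ for its complexification and $L^\perp$ for its annihilator in $(\rr^n)^*$. For $u\in\cc^n$ and $\ell\in(\rr^n)^*$ we set
$$
\delta_u=\sum_ju_jz_j\frac{\partial}{\partial z_j},\qquad \omega_\ell=\sum_j\ell_j\frac{dz_j}{z_j},
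$$
so that $\omega_\ell(\delta_u)=\ell(u)$. Every holomorphic vector field on $\hD$ has a Laurent expansion
$$
Y=\sum_{\alpha\in\zz^n}z^\alpha\delta_{u_\alpha}
$$
on $\hD^*$, and we call the vectors $u_\alpha\in\cc^n$ its \emph{coefficients}. We say that $Y$ is \emph{$D$-complete} if it is complete on $\hD$ and its flow preserves $D$.
\end{notation}

\subsection*{Tangent fields}
For a real vector field $\xi$ on an open subset of $\rr^n$, we consider the distribution $\xi\one_\Omega=\sum_j\xi_j\,\partial\one_\Omega/\partial x_j$.

\begin{lemma}\label{lemma:regular}
Let $\xi$ be a smooth vector field on an open set $U\subseteq\rr^n$. Then $\xi\one_\Omega=0$ on $U$ if and only if $\one_\Omega$ is constant on every integral curve of $\xi$ in $U$.
\end{lemma}

\begin{proof}
Let $\tau_t$ be the local flow of $\xi$. The derivative of $\one_\Omega\circ\tau_t$ in $t$ is $(\xi\one_\Omega)\circ\tau_t$. So $\xi\one_\Omega=0$ if and only if, locally and for small $t$, the sets $\Omega$ and $\tau_t^{-1}\Omega$ agree almost everywhere. Two regular open sets $O,O'$ that agree almost everywhere are equal. Indeed, $O\setminus\overline{O'}$ is open and null, so $O\subseteq\inter\overline{O'}=O'$, and symmetrically.
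\end{proof}

Let $\fr$ be the Lie algebra of real analytic vector fields $\xi$ on $\rr^n$ with $\xi\one_\Omega=0$. By the lemma, the constant fields in $\fr$ are exactly the elements of $L$.

\begin{proposition}\label{proposition:tangent}
Let $Y$ be $D$-complete, with coefficients $u_\alpha$. For every $\alpha\in\zz^n$, the real and imaginary parts of
$$
\xi_\alpha(x)=e^{\alpha\cdot x}u_\alpha+e^{-\alpha\cdot x}\,\overline{u_{-\alpha}}
$$
belong to $\fr$. In particular $\re u_0\in L$.
\end{proposition}

\begin{proof}
Let $\phi_t$ be the flow of $Y$, and write $z=e^{x+i\theta}$ on $\hD^*$. The velocity of $x$ under the flow is
$$
v(x,\theta)=\re\sum_\alpha e^{\alpha\cdot(x+i\theta)}u_\alpha=\frac12\sum_\alpha e^{i\alpha\cdot\theta}\xi_\alpha(x).
$$
The function $\one_\Omega(x)$ is constant along the flow lines in $\hD^*$, so $v(x,\theta)\cdot\nabla\one_\Omega(x)=0$ as a distribution. Taking Fourier coefficients in $\theta$, we get $\xi_\alpha\one_\Omega=0$ on $\hO$.

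We next treat the boundary of the convex set $\hO$. Let $x_0\in\partial\hO$, and let $\ell$ be a linear functional with $\ell\le\ell(x_0)$ on $\hO$. We claim that
\begin{equation}\label{eq:support}
\ell(\xi_\alpha(x_0))=0 .
\end{equation}
By Theorem~\ref{theorem:envelope}(3) we have $\ell_j\ge0$ for $j\in J$. So $\psi(z)=\sum_j\ell_j\log|z_j|-\ell(x_0)$ is plurisubharmonic and non-positive on $\hD$. By the three circles theorem, the function
$$
m_t(x)=\max_\theta\psi\big(\phi_t(e^{x+i\theta})\big)
$$
is convex on $\hO$, and it is non-positive. Fix $x_1\in\hO$ and let $x_s=x_0+s(x_1-x_0)$ for $0<s\le1$. Convexity on $[\varepsilon,1]$ gives $m_t(x_s)\le\frac{s-\varepsilon}{1-\varepsilon}m_t(x_1)$, and hence $m_t(x_s)\le s\,m_t(x_1)$.

The torus over $x_1$ is compact, so $m_t(x_1)\le m_0(x_1)+C|t|$ for small $t$. Also $\psi$ has the constant value $s\,m_0(x_1)$ on the torus over $x_s$. For $z$ in this torus we obtain
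$$
\psi(\phi_t(z))-\psi(z)\le Cs|t| .
$$
Letting $t\to0$ from both sides, we find $|\ell(v(x_s,\theta))|\le Cs$ for all $\theta$. Therefore $|\ell(\xi_\alpha(x_s))|\le2Cs$, and \eqref{eq:support} follows as $s\to0$.

Now let $\xi$ be the real or the imaginary part of $\xi_\alpha$. Let $\pi$ be the nearest point projection onto the closure of $\hO$, and put $d(x)=|x-\pi x|^2$. By \eqref{eq:support}, along an integral curve of $\xi$ we have
$$
\frac{d}{dt}\,d(x)=2\langle\xi(x)-\xi(\pi x),\,x-\pi x\rangle,
$$
which is locally bounded in modulus by a multiple of $d(x)$. By Gronwall's inequality, the local flow of $\xi$ preserves the closure of $\hO$ in both time directions. Hence it preserves $\hO$. An integral curve therefore either avoids $\hO$, and thus $\Omega$, or lies in $\hO$, where $\xi\one_\Omega=0$. In both cases $\one_\Omega$ is constant on it, and Lemma~\ref{lemma:regular} gives $\xi\in\fr$.
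\end{proof}

Let $\mathcal H(D)$ be the closed space of holomorphic vector fields on $\hD$ all of whose coefficients lie in $L_\cc$. These are the fields that are tangent, on a dense subset of $\hD^*$, to the foliation spanned by the fields $\delta_a$ with $a\in L$. For pseudoconvex $D$ this is the Liouville foliation.

\begin{corollary}\label{corollary:foliation}
Let $F:D_1\to D_2$ be a biholomorphism between solid Reinhardt domains. Then $\dim L_1=\dim L_2$ and $F_*\mathcal H(D_1)=\mathcal H(D_2)$.
\end{corollary}

\begin{proof}
Let $a\in L_1$. By \eqref{eq:solid}, the flows of $\delta_a$ and $i\delta_a$ preserve $D_1$, and hence also $\hD_1$. So both $Z=F_*\delta_a$ and $iZ$ are $D_2$-complete. Let $u_\alpha$ be the coefficients of $Z$, and let $\xi_\alpha$ and $\xi'_\alpha$ be the fields that Proposition~\ref{proposition:tangent} associates to $Z$ and $iZ$. Then $\xi_\alpha-i\xi'_\alpha=2e^{\alpha\cdot x}u_\alpha$ annihilates $\one_{\Omega_2}$. Thus $u_\alpha\in(L_2)_\cc$, and $Z\in\mathcal H(D_2)$.

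So on the dense open set $\hD_1^*\cap F^{-1}(\hD_2^*)$, the differential of $F$ maps the first foliation into the second. The same holds for $F^{-1}$, and both assertions follow.
\end{proof}

\subsection*{Invariant hypersurfaces}
A connected, locally closed, real analytic hypersurface $N\subseteq\rr^n$ will be called \emph{invariant} if every element of $\fr$ is tangent to it. We write $W(N)$ for the space of vectors that are tangent to $N$ at all of its points. Note that $L\subseteq W(N)$ when $N$ is invariant.

\begin{lemma}\label{lemma:hypersurfaces}
There are finitely many invariant hypersurfaces $N_1,\dots,N_k$ with $\bigcap_iW(N_i)=L$, where the empty intersection is $\rr^n$.
\end{lemma}

\begin{proof}
By finite dimensionality, it suffices to show that a nonzero vector $a$ that lies in $W(N)$ for every invariant $N$ belongs to $L$. Let $r$ be the maximum of $\dim\fr(x)$, and let $\Sigma=\{x\mid\dim\fr(x)<r\}$. This is a proper real analytic subset of $\rr^n$, defined by the vanishing of minors. By Theorem~\ref{theorem:orbits}(2), it is preserved by the local flows of $\fr$.

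Let $x\notin\Sigma$. Suppose that $a\notin\fr(x)$. Then the Frobenius theorem provides an analytic first integral $f$ of $\fr$ near $x$ with $df_x(a)\neq0$. The level set of $f$ through $x$ is, near $x$, an invariant hypersurface to which $a$ is not tangent, a contradiction. So off $\Sigma$ the constant field $a$ is locally a combination of elements of $\fr$ with smooth coefficients, and it annihilates $\one_\Omega$ there. By Lemma~\ref{lemma:regular}, $\one_\Omega$ is constant on every line parallel to $a$ that misses $\Sigma$.

Let $\Sigma'$ be the set of points near which $\Sigma$ is an analytic hypersurface. The set $\Sigma\setminus\Sigma'$ is contained in a countable union of submanifolds of dimension at most $n-2$; see \cite{BM}. Each of the countably many components of $\Sigma'$ is invariant, because the flows of $\fr$ preserve $\Sigma$. So $a$ is tangent to $\Sigma'$. By Sard's theorem, the image of $\Sigma$ in $\rr^n/\rr a$ has measure zero. Thus $\one_\Omega$ is constant on almost every line parallel to $a$. It follows that $a$ annihilates $\one_\Omega$, that is, $a\in L$.
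\end{proof}

We now show that each invariant hypersurface allows only finitely many weights. The first of the two cases is an elementary relative of Stanton's finiteness theorem for infinitesimal CR automorphisms~\cite{St}.

\begin{lemma}\label{lemma:curved}
Let $N$ be an invariant hypersurface that is not contained in an affine hyperplane. There is a finite set $R\subseteq\zz^n$ such that the coefficients of every $D$-complete field satisfy $u_\alpha\in W(N)_\cc$ for all $\alpha\notin R$.
\end{lemma}

\begin{proof}
Write $W=W(N)$ and fix a norm on $\rr^n/W$. Suppose that the assertion fails. By Proposition~\ref{proposition:tangent} there are $\alpha_i\in\zz^n$ with $|\alpha_i|\to\infty$, and vectors $a_i,b_i\in\rr^n$ with $a_i\notin W$, such that $e^{\alpha_i\cdot x}a_i+e^{-\alpha_i\cdot x}b_i$ is tangent to $N$. This means that
\begin{equation}\label{eq:normal}
\nu(b_i)=-e^{2\alpha_i\cdot x}\,\nu(a_i)
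\end{equation}
whenever $\nu$ is a conormal to $N$ at $x$. We may assume that $\alpha_i/|\alpha_i|\to\beta$. The function $\beta\cdot x$ is not constant on $N$. So there are $s<s'$ for which the open subsets $N_-=N\cap\{\beta\cdot x<s\}$ and $N_+=N\cap\{\beta\cdot x>s'\}$ are nonempty.

By analyticity, a vector that is tangent to a nonempty open subset of $N$ lies in $W$. Hence we can find finitely many points of $N_-$ whose conormals span $W^\perp$, and likewise for $N_+$. Applying \eqref{eq:normal} at these points, we get for all large $i$
$$
\|b_i\|\le Ce^{2s|\alpha_i|}\|a_i\| \qquad\text{and}\qquad \|a_i\|\le Ce^{-2s'|\alpha_i|}\|b_i\|,
$$
with $C$ independent of $i$. Since $s<s'$, this forces $a_i\in W$ for large $i$, a contradiction.
\end{proof}

For a flat hypersurface, tangency alone allows infinitely many weights, and we have to use completeness again.

\begin{lemma}\label{lemma:flat}
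The conclusion of Lemma~\ref{lemma:curved} also holds when $N$ is contained in an affine hyperplane.
\end{lemma}

\begin{proof}
Here $N$ is an open subset of a hyperplane $\{\ell=c\}$, and $W(N)=\ker\ell$. Let $Y$ be $D$-complete with flow $\phi_t$. By Proposition~\ref{proposition:tangent},
$$
e^{\alpha\cdot x}\ell(u_\alpha)+e^{-\alpha\cdot x}\,\overline{\ell(u_{-\alpha})}=0\qquad (x\in N).
$$
If $\ell(u_\alpha)\neq0$, then $\alpha\cdot x$ is constant on $N$, so $\alpha\in\rr\ell$. When $\rr\ell\cap\zz^n=\{0\}$ we may thus take $R=\{0\}$. Otherwise we rescale $\ell$ to be a primitive integer vector, and we show that $R=\{0,\ell,-\ell\}$ works.

Let $\chi=z^\ell$. It maps $\hD^*$ onto an annulus $\mathcal A=\{r_1<|w|<r_2\}$ with $0\le r_1<r_2\le\infty$, and
$$
Y\chi=h\circ\chi,\qquad\text{where } h(w)=\sum_{q\in\zz}\ell(u_{q\ell})\,w^{q+1}.
$$
Fix a small ball $U$ with closure in $\hD^*$. For small $t$ we have $\chi\circ\phi_t=\mu_t\circ\chi$ on $U$, where $\mu_t$ is the local flow of $\dot w=h(w)$. So the meromorphic function $\chi\circ\phi_t$ satisfies $d(\chi\circ\phi_t)\wedge d\chi=0$ on $U$, and hence on $\hD^*$. As $\ell$ is primitive, a monomial change of coordinates turns $\chi$ into $z_1$. Since $\hO$ is convex, the fibres of $\chi$ in $\hD^*$ are therefore connected. Consequently $\chi\circ\phi_t=R_t\circ\chi$ for a nonconstant meromorphic function $R_t$ on $\mathcal A$ that extends $\mu_t$.

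On the dense open subset $\chi(\hD^*\cap\phi_t^{-1}\hD^*)$ of $\mathcal A$, the function $R_t$ takes values in $\mathcal A$ and satisfies $R_{-t}\circ R_t=\mathrm{id}$. An open map that is injective on a dense open set is injective, so $R_t$ is injective on $\mathcal A$. In particular it has no essential singularity at a puncture. It therefore extends meromorphically to the interior $\mathcal A'$ of the closure of $\mathcal A$ in the Riemann sphere. Being open, it maps $\mathcal A'$ into itself, and it is an automorphism of $\mathcal A'$ with inverse $R_{-t}$.

The set $\mathcal A'$ is the sphere, a round disc, or a round annulus with two boundary circles. So $R_t$ is a M\"obius transformation, and the Schwarzian derivative of $\mu_t$ vanishes. Differentiating at $t=0$ gives $h'''=0$. Hence $\ell(u_{q\ell})=0$ for $|q|\ge2$.
\end{proof}

The last three lemmas combine to give the finiteness that we need.

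\begin{theorem}\label{theorem:finite}
There is a finite set $R\subseteq\zz^n$ such that the coefficients of every $D$-complete vector field satisfy $u_\alpha\in L_\cc$ for all $\alpha\notin R$.
\end{theorem}

\section{Isomorphisms of Reinhardt domains}\label{section:reinhardt}

We now apply section~\ref{section:words} with $M_i=\hD_i$ and $\torus=\torus^n$, so that $\ft=\{\delta_{iu}\mid u\in\rr^n\}$.

\subsection*{Semi-graded biholomorphisms}
We borrow the following term from \cite{DM}.

\begin{defi}
A biholomorphism $F:D_1\to D_2$ between solid Reinhardt domains is \emph{semi-graded} if there is a linear bijection $\ell\mapsto\ell'$ from $L_2^\perp$ onto $L_1^\perp$ such that $F^*\omega_\ell=\omega_{\ell'}$ for all $\ell\in L_2^\perp$.
\end{defi}

\begin{proposition}\label{proposition:semi-graded}
Let $F:D_1\to D_2$ be a biholomorphism between solid Reinhardt domains. Then some word in $F$ is semi-graded.
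\end{proposition}

\begin{proof}
Let $\fh=\fg\cap\mathcal H(D_1)$. It is closed, and it is $G$-invariant by Corollary~\ref{corollary:foliation}. The space $\fg$ is the closed span of $D_1$-complete fields, and Laurent coefficients depend continuously on the field. So the conclusion of Theorem~\ref{theorem:finite} holds for all of $\fg$, and $\fh$ is the kernel of the map $Y\mapsto(u_\alpha+(L_1)_\cc)_{\alpha\in R}$. Thus $\fh$ has finite codimension. By Proposition~\ref{proposition:word} we may replace $F$ by a word and assume that $[\ft,F^*\ft]\subseteq\mathcal H(D_1)$. By Corollary~\ref{corollary:foliation}, this gives $[F_*\ft,\ft]\subseteq\mathcal H(D_2)$.

Fix $u\in\rr^n$, and let $u_\alpha$ be the coefficients of the $D_2$-complete field $Y=F_*\delta_{iu}$. For every $v\in\rr^n$,
$$
[\delta_{iv},Y]=\sum_\alpha i(\alpha\cdot v)\,z^\alpha\delta_{u_\alpha}\in\mathcal H(D_2).
$$
Hence $u_\alpha\in(L_2)_\cc$ for all $\alpha\neq0$. Moreover $\re u_0\in L_2$ by Proposition~\ref{proposition:tangent}. So for $\ell\in L_2^\perp$, the function $\omega_\ell(Y)$ is the imaginary constant $\ell(u_0)$.

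We have shown that $F^*\omega_\ell$ takes a constant imaginary value on each field $\delta_{iu}$. These fields span the tangent space over $\cc$ at each point of $\hD_1^*$. Therefore $F^*\omega_\ell=\omega_{\ell'}$ for a real functional $\ell'$. The map $\ell\mapsto\ell'$ is linear and injective. By Corollary~\ref{corollary:foliation} its range lies in $L_1^\perp$, which has the same dimension as $L_2^\perp$.
\end{proof}

The next proposition extracts the graded part of a semi-graded map.

\begin{proposition}\label{proposition:monomial}
Let $F:D_1\to D_2$ be a semi-graded biholomorphism between solid Reinhardt domains. Then there is a monomial map $\phi$ that maps $D_1$ biholomorphically onto $D_2$. Its matrix $A$ maps $\{e_j\mid j\in J(D_1)\}$ onto $\{e_j\mid j\in J(D_2)\}$, and satisfies $AL_1=L_2$ and $F^*\omega_\ell=\omega_{\ell\circ A}$ for all $\ell\in L_2^\perp$.
\end{proposition}

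\begin{proof}
For $i=1,2$ we split $J_i=J(D_i)$ into
$$
I_i=\{j\in J_i\mid e_j\notin L_i\}\qquad\text{and}\qquad K_i=\{j\in J_i\mid e_j\in L_i\}.
$$
The union of the polar sets in $\hD_i$ of the forms $\omega_\ell$, $\ell\in L_i^\perp$, is $\bigcup_{j\in I_i}\hD_i\cap\Pi_j$. Since $F$ is semi-graded, it maps the first of these unions onto the second. By Remark~\ref{remark:topology}, the sets $\hD_i\cap\Pi_j$ are their irreducible components. So there is a bijection $\sigma:I_1\to I_2$ with $F(\hD_1\cap\Pi_j)=\hD_2\cap\Pi_{\sigma(j)}$.

Let $U_i=\hD_i\setminus\bigcup_{j\in I_i}\Pi_j$. This is a pseudoconvex Reinhardt domain with $J(U_i)=K_i$, and $F(U_1)=U_2$. By Remark~\ref{remark:topology}, $F$ induces an isomorphism of first homology groups
$$
A:\bigoplus_{j\notin K_1}\zz e_j\longrightarrow\bigoplus_{j\notin K_2}\zz e_j .
$$
Let $j\in I_1$. Take a small disc in the $z_j$-direction, centred at a point of $\hD_1\cap\Pi_j$ that lies on no other coordinate hyperplane. Its boundary has class $e_j$. On this disc the component $F_{\sigma(j)}$ has exactly one zero, which is simple, and the other components $F_k$ with $k\notin K_2$ have none. Hence $Ae_j=e_{\sigma(j)}$.

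Comparing ranks, we see that $|K_1|=|K_2|$. We extend $\sigma$ by any bijection $K_1\to K_2$, and we extend $A$ to an element of $GL_n(\zz)$ by setting $Ae_j=e_{\sigma(j)}$ for $j\in K_1$.

Let $\ell\in L_2^\perp$. The form $\omega_\ell$ is holomorphic on $U_2$, and its period over a class $\gamma$ is $2\pi i\,\ell(\gamma)$. The same holds for $\omega_{\ell'}$ on $U_1$. So $\ell'(e_j)=\ell(Ae_j)$ for $j\notin K_1$. For $j\in K_1$ both sides vanish. Thus $\ell'=\ell\circ A$, and as $\ell\mapsto\ell'$ is onto $L_1^\perp$, we also get $AL_1=L_2$.

On the connected set $O=\hD_1^*\cap F^{-1}(\hD_2^*)$, the function $\ell(\Log F(z)-A\Log z)$ has differential $\re(F^*\omega_\ell-\omega_{\ell\circ A})=0$. Hence there is $c\in\rr^n$ such that
\begin{equation}\label{eq:affine}
\Log F(z)\in A\Log z+c+L_2\qquad(z\in O).
\end{equation}
A nonzero holomorphic function on $\hD_i^*$ cannot vanish identically on a torus $\Log^{-1}(x)$. So $\Log O=\hO_1$ and $\Log F(O)=\hO_2$. Since $F(D_1)=D_2$, and $\Omega_i$ is invariant under $L_i$, it follows from \eqref{eq:affine} and $AL_1=L_2$ that $A\Omega_1+c=\Omega_2$.

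Let $\phi$ be the monomial map \eqref{eq:monomial} with matrix $A$ and constants $e^{c_i}$. For $j\in J_1$, the variable $z_j$ occurs only in the component $\phi_{\sigma(j)}$, with exponent one. The inverse of $\phi$ has the same form, so $\phi$ is a biholomorphism from $X_{J_1}$ onto $X_{J_2}$. It carries $\Log^{-1}\Omega_1$ onto $\Log^{-1}\Omega_2$. By \eqref{eq:solid}, it carries $D_1$ onto $D_2$.
\end{proof}

\subsection*{Main results}
We now put the two steps together.

\begin{theorem}[Equivalence of Reinhardt domains]\label{theorem:main}
Let $D_1,D_2\subseteq\cc^n$ be biholomorphic Reinhardt domains. Then the solid hulls $D_1^s$ and $D_2^s$ are algebraically equivalent. The domains $D_1$ and $D_2$ themselves are algebraically equivalent in each of the following cases.
\begin{enumerate}
\item $D_1$ is solid. This holds if $D_1$ is pseudoconvex, and also if $D_1=\inter\overline{D_1}$.
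\item $D_1$ meets every coordinate hyperplane.
\item The closure of the logarithmic image of $D_1$ is not a union of parallel lines.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $F:D_1\to D_2$ be biholomorphic. It maps $D_1^s$ onto $D_2^s$, and $\hD_i$ is also the envelope of $D_i^s$. By Proposition~\ref{proposition:semi-graded} we may replace $F$ by a word that is semi-graded as a map $D_1^s\to D_2^s$. This word still maps $D_1$ onto $D_2$. Proposition~\ref{proposition:monomial} now gives the first assertion.

(1) If $D_1=D_1^s$, then $D_2=F(D_1^s)=D_2^s$, and we are done.

(2) Here $\hD_1$ is contractible. By Remark~\ref{remark:topology}, $D_2$ also meets every coordinate hyperplane. So both envelopes are balanced, and Theorem~\ref{theorem:pairs} gives $B\in GL_n(\cc)$ with $B(D_1)=D_2$.

The group $\Gamma=\{C\in GL_n(\cc)\mid C(D_2)=D_2\}$ is closed. Indeed, if $C_k\in\Gamma$ converge to $C$ and $z\in D_2$, then $C_k^{-1}Cz\in D_2$ for large $k$, so $Cz\in D_2$; the same applies to $C^{-1}$. The identity component of $\Gamma$ contains the tori $\torus^n$ and $B\torus^nB^{-1}$, and no compact torus in $GL_n(\cc)$ has dimension greater than $n$. By Theorem~\ref{theorem:tori} there is $C\in\Gamma$ such that $CB$ normalizes $\torus^n$. Then $CB$ is the product of a permutation matrix and a diagonal matrix, and it maps $D_1$ onto $D_2$.

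(3) In this case the space $L_1$ associated to $D_1^s$ is zero, and hence so is $L_2$. By Proposition~\ref{proposition:monomial} we have $dF_i/F_i=\sum_jA_{ij}\,dz_j/z_j$ for every $i$. So the word $F$ is itself a monomial map.
\end{proof}

For pseudoconvex domains the result can be stated in terms of the algebra $\mathcal O(D)$ of holomorphic functions, in the manner of the classification theorems of \cite{DM}. We call an isomorphism between two such algebras \emph{graded} if it sends monomials to scalar multiples of monomials.

\begin{theorem}[Isomorphism in the pseudoconvex case]\label{theorem:pseudoconvex}
For pseudoconvex Reinhardt domains $D_1,D_2\subseteq\cc^n$, the following conditions are equivalent.
\begin{enumerate}
\item $D_1$ and $D_2$ are algebraically equivalent.
\item There is a graded isomorphism between $\mathcal O(D_1)$ and $\mathcal O(D_2)$.
\item $\mathcal O(D_1)$ and $\mathcal O(D_2)$ are isomorphic as complex algebras.
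\item $D_1$ and $D_2$ are biholomorphic.
\end{enumerate}
\end{theorem}

\begin{proof}
The implications $(1)\Rightarrow(2)\Rightarrow(3)$ are clear, and $(4)\Rightarrow(1)$ is Theorem~\ref{theorem:main}. The implication $(3)\Rightarrow(4)$ is classical. By Cartan's Theorem~B, every character of $\mathcal O(D_i)$ is evaluation at a point of $D_i$. So an isomorphism $\Phi:\mathcal O(D_2)\to\mathcal O(D_1)$ is composition with the holomorphic map $(\Phi z_1,\dots,\Phi z_n)$, and the same applies to $\Phi^{-1}$.
\end{proof}

\begin{corollary}[Conjugacy of torus actions]\label{corollary:stein}
Let $M$ be a connected Stein manifold of dimension $n$. Let $T_1$ and $T_2$ be compact $n$-dimensional tori that act on $M$ smoothly and effectively by biholomorphisms. Then $T_1$ and $T_2$ are conjugate in the automorphism group of $M$.
\end{corollary}

\begin{proof}
By the standardization theorem of Barrett, Bedford and Dadok~\cite{BBD}, for $i=1,2$ there is a biholomorphism $f_i$ from $M$ onto a Reinhardt domain $D_i\subseteq\cc^n$ such that $f_iT_if_i^{-1}=\torus^n$. These domains are pseudoconvex, so Theorem~\ref{theorem:main} provides a monomial biholomorphism $\phi:D_1\to D_2$. Monomial maps normalize $\torus^n$. Hence $f_2^{-1}\circ\phi\circ f_1$ conjugates $T_1$ onto $T_2$.
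\end{proof}

\begin{example}
For $\gamma\in\rr^2$, consider the pseudoconvex Reinhardt domain
$$
D_\gamma=\{\,(z_1,z_2,w)\in\cc^2\times\cc^*\mid |z_1|^2|w|^{2\gamma_1}+|z_2|^2|w|^{2\gamma_2}<1\,\}.
$$
It is not hyperbolic, and if $1,\gamma_1,\gamma_2$ are rationally independent, it carries no nonconstant bounded holomorphic function. Here $J=\{1,2\}$ and $L=\rr(-\gamma_1,-\gamma_2,1)$.

If $D_\gamma$ and $D_{\gamma'}$ are biholomorphic, then by Propositions~\ref{proposition:semi-graded} and~\ref{proposition:monomial} some $A\in GL_3(\zz)$ permutes $e_1,e_2$ and carries the first of these lines to the second. This says that $\gamma'\in\pm\gamma+\zz^2$, after possibly interchanging $\gamma_1$ and $\gamma_2$. Conversely, the maps $(z_1w^{k_1},z_2w^{k_2},w^{\pm1})$ and the interchange of $z_1$ and $z_2$ realize all these changes of parameter. So this condition classifies the domains $D_\gamma$ up to biholomorphism.
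\end{example}

\end{document}
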